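\documentclass[reqno,11pt]{amsart}
\usepackage{geometry,mathtools,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\scc}{\mathsf c}
\newcommand{\sd}{\mathsf d}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Sharp spectral gaps at every irrational frequency]
{Sharp Spectral Gaps of the Almost Mathieu Operator at Every Irrational Frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the length of the $k$-th spectral gap of the non-critical almost
Mathieu operator, up to a factor $e^{o(|k|)}$, for every irrational frequency
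$\alpha$. The answer is an explicit function of the coupling $\lambda$ and the
continued fraction of $\alpha$. With $h=|\ln|\lambda||$, it shows that
$\ln|G_k|/|k|$ has lower limit $-\max\{h,2\beta(\alpha)\}$ and upper limit
$-\max\{h-2\beta(\alpha),0\}$. Hence the decay rate found by Ge, You and Zhou for
Diophantine frequencies holds exactly when $\beta(\alpha)=0$, and the gaps decay
exponentially exactly when $2\beta(\alpha)<h$.

The proof uses neither KAM theory nor almost reducibility. It reads the gap label
from approximate eigenfunctions of the dual operator, and reduces each frequency
resonance to a slowly varying Jacobi matrix.
\end{abstract}
\maketitle

\section{Introduction}

The almost Mathieu operator (AMO)
\[
(H_{\lambda,\alpha,\theta}u)(n)=u(n+1)+u(n-1)+2\lambda\cos2\pi(\theta+n\alpha)\,u(n)
\]
on $\ell^2(\Z)$ describes an electron on a square lattice in a magnetic field.
For irrational $\alpha$, its spectrum $\Sigma$ and its integrated density of
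states $N$ do not depend on $\theta$. By the gap labelling theorem \cite{JM},
every bounded gap is the interior of one of the closed intervals
\[
G_k=G_k(\lambda,\alpha)=\{E:\ N(E)\equiv k\alpha \bmod 1\},\qquad k\in\Z\setminus\{0\}.
\]
The label $k$ is the Hall conductance of the gap \cite{TKNN}.

\subsection{Exact exponential asymptotics of the spectral gaps}

Every $G_k$ has positive length when $\lambda\ne0$. This is the Dry Ten Martini
Problem, solved for $|\lambda|\neq1$ by Avila, You and Zhou \cite{AYZ}; for the
recent solution at $|\lambda|=1$ see Borgnia and Faust \cite{BF}. Goldstein asked
how large the gaps are. Put $h=|\ln|\lambda||$. For Diophantine $\alpha$ and
$|\lambda|\ne1$, Ge, You and Zhou \cite{GYZ} proved
\begin{equation}\label{gyz}
\lim_{|k|\to\infty}\frac{\ln|G_k|}{|k|}=-h,
\end{equation}
and remarked that their lower bound should not be expected at all irrational
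frequencies. We find what replaces \eqref{gyz} in general. Let $p_n/q_n$ be the
convergents of $\alpha$, and let
\[
\beta(\alpha)=\limsup_{n\to\infty}\frac{\ln q_{n+1}}{q_n}\in[0,\infty].
\]

\begin{Theorem}\label{rates}
Let $\alpha$ be irrational and $|\lambda|\ne0,1$. Then
\[
\liminf_{|k|\to\infty}\frac{\ln|G_k|}{|k|}=-\max\{h,\,2\beta(\alpha)\},\qquad
\limsup_{|k|\to\infty}\frac{\ln|G_k|}{|k|}=-\max\{h-2\beta(\alpha),\,0\}.
\]
In particular, \eqref{gyz} holds if and only if $\beta(\alpha)=0$.
\end{Theorem}

This follows from a formula for each individual gap. By Aubry duality
$G_k(\lambda)=\lambda G_k(1/\lambda)$ for $\lambda>0$. Also
$G_k(-\lambda)=G_k(\lambda)$ and $G_{-k}=-G_k$. So we assume from now on that
$0<\lambda<1$ and $k>0$. Choose $n$ with $q_n\le 2k<q_{n+1}$, and write
\[
q=q_n,\qquad \delta=|q_n\alpha-p_n|,\qquad k=mq+r,\quad -q/2<r\le q/2,
\]
\[
\Lambda=\lambda^{q/2},\qquad \hat\delta=\max\{\delta,\Lambda\},\qquad
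\Theta=\min\Big\{1,\frac{\Lambda}{m\delta}\Big\}^{2m}\quad(\Theta=1\text{ if }m=0).
\]
Define
\begin{equation}\label{Gamma}
\Gamma_k=\begin{cases}
\delta\hat\delta\,\lambda^{r}\,\Theta, & -q/2<r\le0,\\[1mm]
\delta\hat\delta\,\lambda^{r}\max\{\delta,\lambda^r\}^{-2}\,\Theta, & 0<r<q/2,\\[1mm]
\Lambda\,(\delta/\hat\delta)^{1/2}\,\Theta, & r=q/2.
\end{cases}
\end{equation}

\begin{Theorem}\label{main}
For every irrational $\alpha$ and every $0<\lambda<1$,
\[
\ln|G_k|=\ln\Gamma_k+o(k)\qquad(k\to\infty).
\]
\end{Theorem}

\begin{Remark}
If $(m+1)\delta\ge e^{-o(q)}$, then $\Gamma_k=\lambda^{k+o(k)}$. A resonance can
move the gaps in either direction. For $r=0$ and $\delta>\Lambda$ it enlarges
them, by a factor of about $\delta^{2-2m}$. For $r=0$ and $m\delta<\Lambda$ they
separate Landau levels, and all have size about $\delta\Lambda$. The third line of
\eqref{Gamma} comes from the closed central gap at frequency $p_n/q_n$.
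\end{Remark}

\begin{Remark}
The proof needs $h>0$, and we claim nothing at $|\lambda|=1$. It gives no rate for
the error $o(k)$.
\end{Remark}

We recall what was known. For Diophantine $\alpha$, Leguil, You, Zhao and Zhou
\cite{LYZZ} obtained exponential bounds from both sides, with different rates, and
\cite{GYZ} matched the rates. For $\beta(\alpha)>0$, Liu and Shi \cite{LS} proved
exponential upper bounds at couplings that are small in terms of $\beta(\alpha)$.
Fedotov \cite{Fe} estimated an initial series of gaps at small coupling. For
rational frequencies there are the lower bounds of Choi, Elliott and Yui
\cite{CEY}, refined by Avila and Jitomirskaya \cite{AJ1}. The Landau levels near a
fixed rational were studied by Helffer and Sj\"ostrand \cite{HS} and by Rammal and
Bellissard \cite{RB}. We need that picture uniformly as the denominator grows,
together with the labels and the exponentially small gaps beyond it. We know of no
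earlier sharp two-sided estimate valid for all irrational frequencies.

\subsection{Difficulty, novelty, ideas of the proof}

The proof of \eqref{gyz} reduces the cocycle to a constant at the edge of a gap.
At Liouville frequencies this may be impossible, and the dual operator may have no
eigenfunctions. We work instead with approximate eigenfunctions at one finite
scale.

\subsubsection{Labels as degrees}
The Fourier transform of an even or odd approximate eigenfunction of the dual
operator is a nonvanishing, almost invariant section of the cocycle. Its degree
determines a gap \emph{exactly}, and also locates the eigenfunction. The location
is therefore preserved when the coupling varies, and we can continue both edge
states of $G_k$ from $\lambda=0$. Away from frequency resonances their splitting
is $\lambda^{k+o(k)}$ (Section~\ref{dual}).

This part builds on several known ideas: Jitomirskaya's Lagrange interpolation
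argument \cite{J}, the lower bound for dual sections in \cite{AJ2}, the Wronskian
arguments of \cite{KS,P,AYZ,GYZ}, and monotonicity in the energy \cite{MP,AYZ}.
Continuation from small coupling is also used in \cite{BF}, for a different
quantity.

\subsubsection{Frequency resonances}
When $(m+1)\delta$ is exponentially small in $q$, we eliminate all but two sites
in each period $q$. What remains is a slowly varying Jacobi matrix. We estimate
its level spacings in Section~\ref{chain}. In Section~\ref{res} we match its
levels with the gap labels, by deforming the frequency.

\section{Preliminaries}

\subsection{Almost Mathieu cocycle}
Let
\[
A_E(y)=\begin{pmatrix}E-2\lambda\cos2\pi y&-1\\1&0\end{pmatrix},
\]
and let $\rho(E)=(1-N(E))/2\in[0,\frac12]$ be the fibered rotation number of
$(\alpha,A_E)$. It is continuous in $(\alpha,E)$ and non-increasing in $E$. For
irrational $\alpha$ it is locally constant exactly off $\Sigma$. For rational
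$\alpha$ we average $\rho$ over the phases, and $\Sigma$ is the union of the
spectra.

\subsection{Aubry duality}
For $\theta,\nu\in\{0,\frac12\}$, the dual operator \emph{of type} $(\theta,\nu)$ is
\[
(Ku)(x)=\lambda\big(u(x+1)+u(x-1)\big)+2\cos2\pi(\theta+x\alpha)\,u(x),\qquad x\in\Z+\nu .
\]
It commutes with the reflection $\check u(x)=u(-x)$, and its spectrum lies in
$\Sigma$. For an interval $I$ put $P_I=\det(E-K|_I)$. If $Ku=Eu$ on
$I=[a,b]\ni x$, Cramer's rule gives
\begin{equation}\label{poisson}
P_I\,u(x)=\lambda^{x-a+1}P_{[x+1,b]}\,u(a-1)+\lambda^{b-x+1}P_{[a,x-1]}\,u(b+1).
\end{equation}

We always argue along a sequence of parameters in which a scale $W$ tends to
infinity, $\alpha$ tends to a fixed irrational $\alpha_\infty$, and
$0<\lambda\le\lambda_0<1$. We pass to subsequences freely. The estimates hold
along every such sequence, so they are uniform in the parameters.

\begin{Lemma}\label{upper}
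Suppose $\dist(E,\Sigma)\to0$. Then the $O(W)$-step products of $(\alpha,A_E)$,
and the determinants $P_I$ with $|I|=O(W)$, are at most $e^{o(W)}$ at all phases.
So are the derivatives of $P_I$ of bounded order in $E$, $\alpha$ and the phase at
the centre of $I$.
\end{Lemma}

\begin{proof}
The $P_I$ are entries of products of the matrices
$\left(\begin{smallmatrix}E-2\cos2\pi y&-\lambda^2\\1&0\end{smallmatrix}\right)$.
At frequency $\alpha_\infty$, for $0\le\lambda\le\lambda_0$ and $E\in\Sigma$, this
cocycle and $A_E$ have zero Lyapunov exponent \cite{BJ}. By unique ergodicity
\cite{Fu}, for each $\e>0$ there is $n$ such that all $n$-step products have norm
less than $e^{\e n}$. This is an open condition on $(\alpha,\lambda,E)$. The first
claim follows by compactness and the continuity of $\Sigma$ in $\alpha$
\cite{AMS}. A derivative of $P_I$ is a sum of polynomially many products of
boundedly many $P_J$, with polynomially bounded coefficients.
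\end{proof}

In particular, the transfer matrix of $K$ over $n=O(W)$ sites has norm at most
$\lambda^{-n-o(W)}$. If $\|(K-E)u\|\le\eta$, then \eqref{poisson} holds up to an
error $\eta e^{o(W)}$.

\subsection{Rational frequencies}
Let $\alpha=p/q$ in lowest terms. We use three known facts.
\begin{itemize}
\item[(R1)] (Chambers' formula, see \cite{AMS}.) For the dual potential
$2\cos2\pi(y+xp/q)$, $x\in\Z$, the trace of the transfer matrix over a period is
$\lambda^{-q}(\Delta(E)-2\cos2\pi qy)$, with $\Delta$ monic of degree $q$. One has
$\Sigma=\{|\Delta|\le2+2\lambda^q\}$. At the band edges, $2q\rho\in\Z$ and
$\Delta=(-1)^{2q\rho}(2+2\lambda^q)$.
\item[(R2)] For $0<|r|<q/2$, the gap on which $N\equiv rp/q$ is open, and its
midpoint lies in $G_r(\lambda,\alpha')$ for all irrational $\alpha'$ near $p/q$.
For even $q$, the gap with $N=\frac12$ is closed. (Openness is due to
\cite{CEY,vM}. The label is thus independent of $\lambda$, and it is computed at
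small $\lambda$ in \cite{TKNN}.)
\item[(R3)] If $p/q$ tends to an irrational number, every open gap has length at
least $\lambda^{q/2}e^{-o(q)}$ \cite[\S8]{AJ1}.
\end{itemize}

\subsection{Admissible scales}
Put $S_n=\prod_{j=1}^n|2\sin\pi j\alpha|$. We call the scale $W$
\emph{admissible} if
\[
\max_{n\le100W}|\ln S_n|=o(W).
\]

\begin{Lemma}\label{adm}
Let $|q\alpha-p|=\delta$, with $p,q$ coprime, $q\to\infty$ and $q=O(W)$. If
$200W\delta\le1$ and $W\delta/q\ge e^{-o(q)}$, then $W$ is admissible.
\end{Lemma}

\begin{proof}
Let $u=\ln|2\sin\pi\,\cdot|$ and $u_T=\max\{u,-T\}$. Then
$\e_T=\int u_T=\int(u_T-u)\to0$ as $T\to\infty$. For fixed $T$, unique ergodicity
gives $\sum_{j\le n}u_T(j\alpha)=n\e_T+o(W)$. It remains to bound the sum of
$(u_T-u)(j\alpha)\ge0$.

If $q\nmid j$, then $\|j\alpha\|_{\R/\Z}\ge\frac12\|jp/q\|_{\R/\Z}$. By comparison
with the integral, these terms contribute $O((W+q)\e_T)$. If $j=iq$ with
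$i\le M=100W/q$, then $\|j\alpha\|_{\R/\Z}=i\delta$. These terms contribute at
most $M\big(1+\ln_+\frac1{M\delta}\big)=o(W)$.
\end{proof}

\section{Quantitative Aubry duality at an admissible scale}\label{dual}

In this section $W$ is admissible. A quantity is \emph{negligible} if it is
$O(\lambda^{cW})$ for some fixed $c>0$. A \emph{mode} with energy $e$ and error
$\eta$ is a real unit vector $v$, even or odd, supported in $[-10W,10W]$, such
that $\|(K-e)v\|\le\eta$ and $\eta$ is negligible. Statements about gaps assume
that $\alpha$ is irrational; the others do not.

\subsection{The label of a mode}
For a finitely supported $u$ put
\[
f_u(y)=\sum_xu(x)e^{2\pi ixy},\qquad
\Phi_u(y)=\big(f_u(y),\ e^{2\pi i\theta}f_u(y-\alpha)\big).
\]
If $u$ is supported in $[-10W,10W]$, Fourier transformation gives
\begin{equation}\label{inv}
A_e(y)\Phi_u(y)=e^{2\pi i\theta}\Phi_u(y+\alpha)+O\big(\sqrt W\,\|(K-e)u\|\big).
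\end{equation}
For a mode, $\Phi_v$ is real, after multiplication by $i$ if $v$ is odd. For
$d\in2\Z+2\nu$ put
\[
I_d=\{E:\ \rho(E)\equiv\theta-d\alpha/2\bmod1\}.
\]
If $d\neq0$ and $I_d$ is not empty, then $I_d=G_d$.

\begin{Lemma}\label{label}
Let $u$ be a unit vector supported in $[-X,X]$, $X\le10W$, with $f_u$ real and
$\|(K-e)u\|\le\eta$ negligible. Then $|\Phi_u(y)|\ge e^{-o(W)}$ for all $y$.
Define the \emph{label} $d$ of $u$ by requiring that $\Phi_u$ makes $-d/2$ turns
over $[0,1]$. Then $|d|\le2X$, and $e$ is within $\eta e^{o(W)}$ of an endpoint
of $I_d$.
\end{Lemma}

\begin{proof}
Up to a unimodular factor, $f=f_u$ is a polynomial of degree $n\le2X$ in
$e^{2\pi iy}$. By \eqref{inv} and Lemma~\ref{upper},
$|f(y_0+j\alpha)|\le e^{o(W)}(|\Phi_u(y_0)|+\eta)$ for $0\le j\le n$. Interpolate
$f$ at these points. The Lagrange denominators are $S_jS_{n-j}$, and the
numerators are at most $e^{o(W)}$ by unique ergodicity. Hence
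$1\le\sup|f|\le e^{o(W)}(|\Phi_u(y_0)|+\eta)$, which is the first claim. Also
$|d|\le2X$, since $f$ has at least $|d|$ zeros in $[0,1)$.

Applying \eqref{inv} twice, we get
\begin{equation}\label{mono}
\det\big(\Phi_u(y+2\alpha),\,A_{e+\tau}(y+\alpha)A_{e+\tau}(y)\Phi_u(y)\big)
=-\tau|\Phi_u(y+\alpha)|^2+O\big(W(\eta+\tau^2)\big).
\end{equation}
Choose $\tau=\eta e^{o(W)}$ so that the first term dominates. Two steps at energy
$e+\tau$ then turn the direction field $\Phi_u$ slightly clockwise relative to
itself, and two steps at $e-\tau$ turn it counterclockwise. Iterating these
inequalities between lifted angles, we obtain
\begin{equation}\label{rot}
\rho(e+\tau)\le\rho_d\le\rho(e-\tau)\qquad\text{for some }\rho_d\equiv\theta-d\alpha/2\bmod 1 .
\end{equation}
So $\dist(e,I_d)\le\tau$. Finally $\dist(e,\Sigma)\le\eta$, and the interior of
$I_d$ does not meet $\Sigma$.
\end{proof}

The lower bound shows that the label is constant in continuous families of modes,
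and unchanged by negligible perturbations.

\begin{Lemma}\label{oneside}
Let $\varphi$ be a real unit vector supported in $[x_-,x_+]\subset(0,10W]$, with
$\|(K-e)\varphi\|\le\eta$ negligible. Then the modes
$(\varphi\pm\check\varphi)/\sqrt2$ have the same label $d$, and
\[
2x_-\le|d|\le2x_+,\qquad |I_d|\le\eta e^{o(W)}.
\]
\end{Lemma}

\begin{proof}
Lemma~\ref{label} applies to
$(e^{i\chi}\varphi+e^{-i\chi}\check\varphi)/\sqrt2$ for every real $\chi$. So the
sections $\Psi_\chi=\operatorname{Re}(e^{i\chi}\Phi_\varphi)$ never vanish, and
they have a common label. Hence the matrix with columns
$\operatorname{Re}\Phi_\varphi$ and $\operatorname{Im}\Phi_\varphi$ is everywhere
invertible. Its first row therefore makes as many turns as its first column, up to
sign. That row is $f_\varphi$, whose winding number lies in $[x_-,x_+]$ by the
argument principle.

For each $y$, the directions of the $\Psi_\chi(y)$ cover the circle. By
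\eqref{mono} and compactness, two steps at energy $e\pm\tau$ move the coordinate
$\chi$ in a fixed direction, by at least a fixed amount. So both inequalities in
\eqref{rot} are strict, and $I_d\subset(e-\tau,e+\tau)$.
\end{proof}

\subsection{The location of a mode}

\begin{Lemma}\label{lagr}
Fix $0<\e\le\frac1{10}$ and let $\ell=\lfloor\e W\rfloor$. If
$|x_1|,|x_2|\le10W$ and $\big||x_1|-|x_2|\big|\ge\ell$, then
$|P_I|\ge e^{-o(W)}$ for some interval $I$ of $\ell$ sites whose centre is within
$0.4\ell$ of $x_1$ or $x_2$.
\end{Lemma}

\begin{proof}
By symmetry assume $0\le x_1<x_2$. If $I$ has centre $y$, then
$P_I=Q(2\cos2\pi(\theta+y\alpha))$, where $Q$ has degree $\ell$ and leading
coefficient $\pm1$. Choose $\ell+1$ positive centres $y_j$ that form two runs,
one in $[x_1,x_1+0.4\ell]$ and one in $[x_2-0.4\ell,x_2+0.4\ell]$. With
$\xi_j=2\cos2\pi(\theta+y_j\alpha)$ we have
\[
\sum_j\frac{Q(\xi_j)}{\prod_{i\ne j}(\xi_j-\xi_i)}=\pm1,\qquad
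|\xi_j-\xi_i|=|2\sin\pi(y_j-y_i)\alpha|\,|2\sin\pi(y_j+y_i)\alpha| .
\]
Each denominator is a product of boundedly many ratios $S_n/S_{n'}$, and so is at
most $e^{o(W)}$ and at least $e^{-o(W)}$. Hence some $|Q(\xi_j)|\ge e^{-o(W)}$.
\end{proof}

\begin{Proposition}\label{loc}
Let $v$ be a mode with error $\eta$ and label $d$. Then $|v|$ attains its maximum
at $|x|=|d|/2+o(W)$, and
\[
|v(x)|\le\lambda^{\left||x|-|d|/2\right|-o(W)}+\eta e^{o(W)} .
\]
\end{Proposition}

\begin{proof}
Let $|v|$ be maximal at $x_0\ge0$. Fix $\e$, put $\ell=\lfloor\e W\rfloor$, and
let $D(x)$ be the distance from $x$ to $\{y:||y|-x_0|\le\ell\}$. By
\eqref{poisson}, $P_I(e)$ is negligible for all $I$ of length $\ell$ centred
within $0.4\ell$ of $x_0$. By Lemma~\ref{lagr}, every $x$ with $D(x)>0$ and
$|x|\le10W$ is therefore within $0.4\ell$ of the centre of an interval $[a,b]$ of
length $\ell$ with $|P_{[a,b]}(e)|\ge e^{-o(W)}$. So
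\begin{equation}\label{contr}
|v(x)|\le e^{o(W)}\big(\lambda^{x-a+1}|v(a-1)|+\lambda^{b-x+1}|v(b+1)|+\eta\big).
\end{equation}
Let $M=\max_x(|v(x)|-\lambda^{(1-\e)D(x)})$. If $M>0$, the maximum is attained
where $D(x)>0$, and \eqref{contr} gives $M\le M/2+\eta e^{o(W)}$. Since $\e$ is
arbitrary, the asserted bound holds with $x_0$ in place of $|d|/2$.

Fix $\e$ again. If $x_0>2\e W$, apply Lemma~\ref{oneside} to the normalized
restriction of $v$ to $[x_0-\e W,x_0+\e W]$. It gives
$||d|-2x_0|\le2\e W$. Otherwise apply Lemma~\ref{label} to the restriction of $v$
to $[-3\e W,3\e W]$, which gives $|d|\le6\e W$. Hence $x_0=|d|/2+o(W)$.
\end{proof}

Let $v(\circ)$ denote the initial value of a mode. It is $v(\frac12)$ if
$\nu=\frac12$. If $\nu=0$, it is $v(0)$ for even $v$ and $v(1)$ for odd $v$. For
an even mode $v_+$ and an odd mode $v_-$ with energies $e_\pm$ and errors at most
$\eta$, summation by parts gives
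\begin{equation}\label{wr}
|e_+-e_-|\,\Big|\sum_{x>0}v_+(x)v_-(x)\Big|=(1+2\nu)\,\lambda\,|v_+(\circ)v_-(\circ)|+O(\eta).
\end{equation}

\begin{Lemma}\label{sep}
Let $v_1,v_2$ be modes of the same type, with energies $e_1,e_2$ and errors at
most $\eta$, both negligible outside $[-L,L]$.
\begin{enumerate}
\item If they have the same parity and $\lambda^{-L}(|e_1-e_2|+\eta)$ is
negligible, then $v_1=\pm v_2$ up to a negligible error.
\item If they have opposite parities and $\lambda^{-2L}\eta$ is negligible, then
$|e_1-e_2|\ge\lambda^{2L+o(W)}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
On $[-L,L]$, a mode equals $v(\circ)p+O(\eta\lambda^{-L-o(W)})$, where $p$ is the
exact solution of the same parity with $p(\circ)=1$. This gives (1), on regarding
$v_2$ as a mode with energy $e_1$. It also gives
$|v(\circ)|\ge\lambda^{L+o(W)}$, so (2) follows from \eqref{wr}.
\end{proof}

\subsection{The two edges of a gap}

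\begin{Proposition}\label{exist}
Let $0<|k|\le W/100$. Take the type with $2\nu\equiv k\bmod 2$ and
$\theta-k\alpha/2\in(0,\frac12)\bmod1$. Then there are an even mode $v_+$ and an
odd mode $v_-$ of label $k$, supported in $[-W,W]$, with error at most
$\lambda^{W/2}$. Their energies are within $\lambda^{W/3}$ of the two distinct
endpoints of $G_k$.
\end{Proposition}

\begin{proof}
Fix the parity, and let $\Omega$ be the set of $\lambda\in(0,\lambda_0]$ for which
such a mode exists. It is closed in $(0,\lambda_0]$, by compactness and the
continuity of the label.

It contains all small $\lambda$. Indeed, at $\lambda=0$ the restriction of $K$ to
$[-W,W]$ has simple spectrum in each parity sector. So it has an eigenvector close
to $(\delta_{k/2}\pm\delta_{-k/2})/\sqrt2$ whose end values are
$O(\lambda^{W-|k|/2-1})$. The limiting section is proportional to
$(\cos t,\cos(t-2\pi(\theta+k\alpha/2)))$ with $t=\pi ky+\text{const}$. Since
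$\sin2\pi(\theta+k\alpha/2)<0$, it makes $-k/2$ turns.

To see that $\Omega$ is open, it is enough to replace a given mode $v$ by one with
the same label and error at most $\lambda^{0.7W}$. Use the notation of the proof
of Proposition~\ref{loc} with $\e=\frac1{100}$. There is $X\in[0.8W,0.9W]$ with
$|P_{[X-\ell+1,X]}(e)|\ge e^{-o(W)}$. The restriction of $v$ to $[-X,X]$ has error
at most $\lambda^{0.49W}$. So $K|_{[-X,X]}$ has a unit eigenvector $u$ of the same
parity, whose eigenvalue is within $2\lambda^{0.49W}$ of $e$. The lower bounds on
the determinants persist at this eigenvalue. Thus \eqref{contr} holds for $u$,
with $\eta=0$; for $x$ near $\pm X$ we use $\pm[X-\ell+1,X]$ and
$u(\pm(X+1))=0$. The same maximum argument gives
$|u(x)|\le\lambda^{0.99D(x)}$. So $u$, extended by zero, has error at most
$\lambda^{0.7W}$. It has label $k$ by Lemma~\ref{sep}(1) with $L=W/25$.

Hence $\Omega=(0,\lambda_0]$. By Lemma~\ref{label}, each of the two energies is
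within $\lambda^{W/2-o(W)}$ of an endpoint of $G_k$. By Proposition~\ref{loc} and
Lemma~\ref{sep}(2), they differ by at least $\lambda^{W/50+o(W)}$.
\end{proof}

Taking $W=q_{n+1}/400$, which is admissible by Lemma~\ref{adm}, one recovers the
theorem of \cite{AYZ} that all gaps are open.

\begin{Proposition}\label{nonres}
Fix $\lambda$. If $W=100k$ is admissible, then $|G_k|=\lambda^{k+o(k)}$.
\end{Proposition}

\begin{proof}
Take $v_\pm$ from Proposition~\ref{exist}. By Proposition~\ref{loc} and the bound
on transfer matrices, $|v_\pm(\circ)|=\lambda^{k/2+o(k)}$. In view of \eqref{wr},
it suffices to show that $|\sum_{x>0}v_+v_-|\to\frac12$.

Lemma~\ref{oneside}, applied to the restriction of $v_+$ to $x>0$, gives
$|G_k|\le\lambda^{k/2-o(k)}$. So $|e_+-e_-|$ obeys this bound, and so does the
Wronskian of $v_+$ and $v_-$ at every site, as one sees by summing from $+\infty$.
Let $x_0=k/2+o(k)$ be a maximum point of $|v_+|$, and choose $c$ so that
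$v_--cv_+$ vanishes at $x_0$. Its value at $x_0+1$, and its error at energy $e_+$,
are at most $\lambda^{k/2-o(k)}$. Hence it is negligible on $|x-k/2|\le k/10$. On
the rest of the half-line both modes are negligible. So $v_-=cv_++o(1)$ in
$\ell^2(x>0)$, and $|c|\to1$.
\end{proof}

\section{Level spacings of a slowly varying chain}\label{chain}

From now on $\lambda$ is fixed and $q\to\infty$. We write $A\approx B$ if
$\ln|A/B|=o(q)$, and call a quantity \emph{tiny} if it is $O(e^{-cq})$ for some
fixed $c>0$. The constants in $\lesssim$ and $\asymp$, and the constants $C$, are
absolute. Let $\omega=e^{o(q)}$ tend to infinity, and put $s_0=\omega^{-100}$.

\subsection{The chain}
Let $\kappa\in\{0,\frac12\}$ and $\delta>0$. The chain consists of the $n$
\emph{cells} $j\in\Z+\kappa$ with $|s_j|\le s_0$, where $s_j=j\delta$. Each cell
has two sites, with amplitudes $z_j=(a_j,b_j)$. The Jacobi matrix $J$ has the
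eigenvalue equation
\begin{equation}\label{ssh}
\begin{aligned}
F(s_j)\,a_j&=t_1(s_j)\,b_j+t_2(s_j-\tfrac\delta2)\,b_{j-1},\\
F(-s_j)\,b_j&=t_1(s_j)\,a_j+t_2(s_j+\tfrac\delta2)\,a_{j+1},
\end{aligned}
\qquad F=e-f ,
\end{equation}
with terms outside the chain omitted. Here $f$, $t_1>0$ and $t_2\ne0$ are real
functions on $[-2s_0,2s_0]$. Written without an argument, $t_i$ means $t_i(0)$. In
this section
\[
\Lambda^2=t_1|t_2|,\qquad\gamma=|t_1+t_2|,\qquad\sigma=-\sgn t_2,
\]
\[
Y_e(s)=\sigma\big[F(s)F(-s)-(t_1(s)+t_2(s))^2\big],\qquad
\Pi_e(s)=F(s)F(-s)-t_1(s)^2 .
\]
We assume the following.
\begin{itemize}
\item[(H1)] $f(0)=0$ and $|f'|,|f''|\le\omega$. The $t_i$ are even, and
$|t_i''|\le\omega|t_i|$. The number $\Lambda$ is tiny, and $\ln\Lambda=O(q)$.
\item[(H2)] Either (I) $\omega^{-1}\le t_1\le\omega$, or (II) $t_1$ is tiny,
$t_1\ge(1-o(1))|t_2|$, $\sigma=1$ and $f'=\pm1+o(1)$.
\item[(H3)] $Y_e''=-2+o(1)$, for $|e-t_1|\le\omega^{-90}$ in case (I) and for
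$|e|\le\omega^{-90}$ in case (II).
\end{itemize}
Then also $\sigma\Pi_e''=-2+o(1)$, and $|t_2f'|\lesssim\Lambda$.

If $\sigma=1$, let $e_i$ be the $(n+i)$-th eigenvalue of $J$ from the bottom. If
$\sigma=-1$, let it be the $i$-th from the top. In case (I) we consider only
$i\ge1$. By comparison with the decoupled cells, these eigenvalues lie in the range
of (H3). The matrix $J$ commutes with the reflection
$a_j\leftrightarrow b_{-j}$, and consecutive eigenvectors have opposite parities.
Put $g_\iota=|e_{\iota+1}-e_\iota|$.

\begin{Proposition}\label{model}
There are absolute constants $C_1\gg C_0\gg1$ with the following property. Let
$M=|\iota|+1$, assume $M\delta\le s_0/C_1$, and put
$T=C_0M\delta\max\{M\delta,\Lambda\}$.
\begin{enumerate}
\item For $e=e_\iota,e_{\iota+1}$ we have $|e^2-\gamma^2|\le T$. Half of the mass
of the unit eigenvector lies in $|s_j|\le C\sqrt T$, and its values in the end
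cells are at most $(\omega^C\Lambda)^{s_0/(2\delta)-2}$.
\item Suppose $M\delta\le\Lambda e^{o(q)}$, and that $t_1>|t_2|$ or
$\gamma^2\le T$. Then
\[
g_0\approx\max\{\gamma,\sqrt{\delta\Lambda}\},\qquad
g_\iota=\frac{\delta\Lambda\,e^{o(qM)}}{\max\{\gamma,\sqrt{\delta\Lambda}\}}\quad(\iota\ge1).
\]
\item Suppose $\Lambda/(M\delta)$ is tiny and $\iota\equiv2\kappa\bmod2$. Then
\[
g_0\approx t_1,\qquad
g_\iota=\frac{\chi\,\delta^2}{t_1}\Big(\frac\Lambda{\iota\delta}\Big)^{2\iota}e^{o(qM)}\quad(\iota\ge1).
\]
Here $\chi=(t_1/\max\{t_1,\delta\})^2$ in case {\rm(II)} with $f'<0$, and
$\chi=1$ otherwise. If $\iota\ge1$ is bounded, both eigenvectors are tiny outside
the cells $\pm\iota/2$. If moreover $t_1/\delta$ is tiny, then $b_{\iota/2}$ is
tiny when $f'>0$, and $a_{\iota/2}$ is tiny when $f'<0$.
\end{enumerate}
\end{Proposition}

\subsection{Proof of (1)}
\textbf{Step 1: Counting eigenvalues.}
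Take $e>0$ with $Y_e(0)=\sigma(e^2-\gamma^2)=T$. Call the cells with
$|s_j|\le\sqrt T/2$ central. On them $F(\pm s_j)\asymp e$ and $Y_e(s_j)\ge T/2$.
For $a$ supported in the interior of the central cells, eliminating the sites $b$
from $J-e$ leaves the quadratic form
\[
Q(a)=\sum_j\frac{(t_1(s_j)a_j+t_2(s_j+\frac\delta2)a_{j+1})^2}{F(-s_j)}-\sum_jF(s_j)a_j^2 .
\]
Use the identity
$(t_1a+t_2a')^2=-t_1t_2(a'-a)^2+(t_1+t_2)(t_1a^2+t_2a'^2)$, and note that
$(t_1+t_2)t_2/F$ changes by $O(\delta\Lambda/e)$ from one cell to the next. This
gives
\[
\sigma Q(a)=\sum_j\frac{(1+o(1))\Lambda^2(a_{j+1}-a_j)^2-(Y_e(s_j)+O(\delta\Lambda))\,a_j^2}{F(-s_j)} .
\]
This is negative on a sine profile supported on $C(1+\Lambda/\sqrt T)$ cells. For
large $C_0$, the central cells contain more than $M+3$ separated such profiles.

In case (I), $F>0$ on all sites $b$, so we may eliminate all of them. In case
(II), choose in each non-central cell the site where $f\le0$, and in each central
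cell the site $b$. After we discard at most two of these sites, none are adjacent,
so $J-e$ is negative definite on them. In both cases the min-max principle gives
$\sigma e_i<\sigma e$ for $i\le M$. In case (II), $-J$ is equivalent to the chain
with $-f$, so also $e_i>-e$ for $i\ge1-M$. Hence $Y_e(0)\le T$ at
$e=e_\iota,e_{\iota+1}$.

\textbf{Step 2: A second order equation.}
Multiply the first equation in \eqref{ssh} by $F(-s_j)$, and substitute the second
equation for the cells $j$ and $j-1$. With
$\tau_j=t_1(s_j)|t_2(s_j+\frac\delta2)|=(1+o(1))\Lambda^2$ we obtain
\begin{equation}\label{second}
\tau_j(a_{j+1}-a_j)-\tau_{j-1}(a_j-a_{j-1})=-Y_e(s_j)a_j+O(\delta\Lambda)(|a_j|+|b_{j-1}|).
\end{equation}
The reflected equation holds for $b$. In an end cell there is a further term
$O(\Lambda^2)z_j$, which is harmless since $\Lambda\ll s_0$. Multiply by $a_j$,
respectively $b_j$, and sum. By (H3),
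\begin{equation}\label{energy}
\tfrac12\sum_js_j^2|z_j|^2\le(Y_e(0)+C\delta\Lambda)\|z\|^2 .
\end{equation}
This gives $Y_e(0)\ge-C\delta\Lambda$ and the concentration of the mass.

For $|s_j|\ge s_0/2$ we have $|\Pi_e(s_j)|\gtrsim s_0^2$. Inverting the
$2\times2$ block of the cell gives
$|z_j|\le\omega^C\Lambda\max|z_{j\pm1}|$, and the bound in the end cells follows.
\qed

\subsection{Proof of (2)}
Put $\bar\gamma=\max\{\gamma,\sqrt T\}$, $\xi=\sqrt T/\Lambda\le e^{o(q)}$ and
$L=C\sqrt T/\delta$. Up to factors $e^{o(qM)}$, we may replace $T$ by
$\delta\Lambda$ in the result.

\textbf{Step 1: Upper bound.}
If $\gamma\le C\sqrt T$, then (1) gives $g_\iota\lesssim\sqrt T\asymp T/\bar\gamma$.
Otherwise $t_1>|t_2|$, and each of $e_\iota,e_{\iota+1}$ is within $O(T/\gamma)$
of $\pm\gamma$. In case (I) the sign is $+$. In case (II), deform $t_2$ to zero.
By \eqref{energy}, $0$ is never an eigenvalue along the way, and at the end each
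cell has one negative eigenvalue. So $e_0<0<e_1$. Hence $g_0\asymp\gamma$, and
$g_\iota\lesssim T/\bar\gamma$ for $\iota\ge1$.

\textbf{Step 2: Lower bound.}
It remains to show that $g_\iota\ge e^{-o(qM)}\delta\Lambda/\bar\gamma$ for
$\iota\ge0$. We may assume $g_\iota\le T/\bar\gamma$. Let $z^\pm$ be the two unit
eigenvectors, with parities $\pm$ and eigenvalues $e^\pm$. Let $t_c$ be the bond
at the centre of the chain, so $t_c=t_1$ if $\kappa=0$ and $t_c=t_2$ if
$\kappa=\frac12$. Let $t_o$ be the other one of $t_1,t_2$. Let $\zeta_\pm$ be the
modulus of $z^\pm$ at the ends of the central bond. As in \eqref{wr},
\[
g_\iota\ge|t_c|\,\zeta_+\zeta_- .
\]

On $|j|\le L$ we have $|Y_e|\lesssim T$. By \eqref{second}, the quantity
$|z_j|+\xi^{-1}|z_j-z_{j-1}|$ grows there at most by a factor $Ce^{C\xi L}$ if
$\xi\le1$, and by $e^{o(q)L}$ if $\xi\ge1$. In the first case $\xi L\lesssim M$,
and in the second $L\lesssim M$. So the growth is $e^{o(qM)}$.

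To find the initial value, use \eqref{ssh} next to the central bond. If
$\kappa=0$, then $a_0=\pm b_0$, and
\[
a_1-a_0=\frac{e^\pm\mp(t_1+t_2(\frac\delta2))}{t_2(\frac\delta2)}\,b_0 .
\]
By symmetry this also determines $b_0-b_{-1}$, and then \eqref{second} controls
$b_1-b_0$. If $\kappa=\frac12$, then $z_{-1/2}=\pm(b_{1/2},a_{1/2})$, and
\[
b_{1/2}\mp a_{1/2}=\frac{F(\frac\delta2)\mp(t_1(\frac\delta2)+t_2)}{t_1(\frac\delta2)}\,a_{1/2}.
\]
In both cases, since $\xi\ge\delta/\Lambda$, the concentration of the mass gives
\[
1\le e^{o(qM)}\sqrt L\,\zeta_\pm B_\pm,\qquad
B_\pm=1+\frac{|e^\pm\mp(t_1+t_2)|}{|t_o|\,\xi}.
\]
By (1), one of the two numerators is $O(T/\bar\gamma)$ and the other is
$O(\bar\gamma)$. If $t_1\ge2|t_2|$ then $\bar\gamma\gtrsim t_1$, and otherwise
$|t_o|\asymp\Lambda$. In either case one of $B_\pm$ is $O(1+\xi)$, and the other
is $O\big((1+\xi)\bar\gamma/(|t_o|\xi)\big)$. Therefore
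\[
g_\iota\ge e^{-o(qM)}\frac{|t_ct_o|\,\xi}{L\bar\gamma}\asymp e^{-o(qM)}\frac{\delta\Lambda}{\bar\gamma}.
\]
\qed

\subsection{Proof of (3)}
Removing the bonds $t_2$ moves the eigenvalues by at most $3|t_2|$, and leaves the
roots of the equations $\Pi_e(s_j)=0$.

Let $\iota=0$. If $|t_2|\le t_1/10$, this already gives $g_0\asymp t_1$.
Otherwise $t_1\asymp\Lambda\ll\delta$. Eliminating all other cells then perturbs
the cell $0$ by $O(t_2^2/\delta)=o(t_1)$, with the same result.

\textbf{Step 1: The well.}
Let $\iota\ge1$, and put
\[
j_*=\iota/2,\qquad s_*=j_*\delta,\qquad R=\max\{t_1,s_*\},\qquad\varrho=|t_2|R/s_*^2 .
\]
The number $\varrho$ is tiny. By (H3), the larger root in the cell $j$ is strictly
monotone in $|j|$. So without the bonds $t_2$, both $e_\iota$ and $e_{\iota+1}$
equal the larger root in the cell $j_*$, which is $\asymp R$. Hence for $e$
between $e_\iota$ and $e_{\iota+1}$,
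\[
\sigma\Pi_e(s_j)=(1+o(1))(s_*^2-s_j^2)+O(t_2R).
\]
Call the set of $j$ with $||j|-j_*|<\max\{1,\sqrt\varrho\,\iota\}$ the
\emph{well}. Outside the well the error term is of lower order, and the inverse of
the block of the cell $j$ has norm
\begin{equation}\label{cellinv}
\lesssim\max\{R,|s_j|\}/|\Pi_e(s_j)|\lesssim\sqrt\varrho/|t_2| .
\end{equation}
So a solution is tiny outside the well, relative to its norm. For bounded $\iota$
the well is $\{\pm j_*\}$. If $t_1/\delta$ is tiny we are in case (II), and
$F(-s_*)\gtrsim\delta$ when $f'>0$, while $F(s_*)\gtrsim\delta$ when $f'<0$. With
\eqref{ssh}, this proves the assertions about eigenvectors.

\textbf{Step 2: Reduction to a half-line.}
Let $J'$ be the restriction of $J$ to $j\ge j_1=1-\kappa$, and let $J'_w$ be $J'$
with $w$ added to its first diagonal entry. Separate the parities, and eliminate
the cell $0$ if $\kappa=0$. Then $\det(J-e)$ is the product of the two numbers
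$\det(J'_{w_\pm}-e)$, times $\Pi_e(0)$ if $\kappa=0$. Here
\[
w_\pm=\pm t_2\quad(\kappa=\tfrac12),\qquad
w_\pm=\frac{t_2(\frac\delta2)^2}{e\mp t_1}\quad(\kappa=0).
\]
By \eqref{cellinv}, $|w_\pm|\le|t_2|$ and $\partial_ew_\pm=o(1)$.

Let $e$ lie strictly between $e_\iota$ and $e_{\iota+1}$. The number of
eigenvalues below $e$ is $n+\iota$ if $\sigma=1$, and $2n-\iota$ if $\sigma=-1$.
We have $n\equiv2\kappa+1$ and $\iota\equiv2\kappa\bmod2$, and
$\sigma\Pi_e(0)>0$. It follows that the two determinants have opposite signs. They
are values of an affine function of $w$. So there is a unique $w(e)$ between
$w_\pm$ for which $J'_{w(e)}$ has an eigenvector $z$ with eigenvalue $e$, and
$w'(e)=\|z\|^2/a_{j_1}^2\ge1$. At the ends of the interval, $w(e)$ equals $w_+$
and $w_-$ in some order. By the mean value theorem, for some such $e$,
\begin{equation}\label{split}
g_\iota\asymp|w_+-w_-|\,\frac{a_{j_1}^2}{\|z\|^2},\qquad
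|w_+-w_-|\asymp\begin{cases}|t_2|,&\kappa=\frac12,\\ t_1t_2^2/s_*^2,&\kappa=0.\end{cases}
\end{equation}

\textbf{Step 3: Growth towards the well.}
Regard the boundary term $wa_{j_1}$ as $t_2b_{j_1-1}$, so that
$|b_{j_1-1}|\le2|a_{j_1}|$. Solving \eqref{ssh} in the cell $j$ gives
\[
\Pi_e(s_j)a_j=F(-s_j)t_2(s_j-\tfrac\delta2)b_{j-1}+t_1(s_j)t_2(s_j+\tfrac\delta2)a_{j+1}.
\]
By \eqref{cellinv} and induction, for all $j\ge j_1$ to the left of the well,
\[
|b_j|\le|a_{j+1}|,\qquad |a_{j+1}|=(1+o(1))\,\frac{s_*^2-s_j^2}{\Lambda^2}\,|a_j| .
\]

Suppose $\iota\to\infty$. The product of these factors is
$(\iota\delta/\Lambda)^{\iota}e^{o(q\iota)}$. The well has $o(\iota)$ cells, and a
solution grows by at most $e^{O(q)}$ across each. So \eqref{split} gives
$g_\iota=(\Lambda/\iota\delta)^{2\iota}e^{o(q\iota)}$. This is the claim, because
$\ln(\chi\delta^2/t_1)=o(q\iota)$.

Suppose $\iota$ is bounded. Then
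$|a_{j_*}/a_{j_1}|\approx(\delta/\Lambda)^{2(j_*-j_1)}$,
$\|z\|\asymp|z_{j_*}|$, and $t_1(s_*)b_{j_*}=(F(s_*)+O(t_2))a_{j_*}$. In case (I),
$F(s_*)\asymp t_1$. In case (II) with $f'>0$ we have $F(-s_*)\asymp R$ and
$\Pi_e(s_*)=O(t_2R)$, so $|F(s_*)|\lesssim t_1$. In these cases
$\|z\|\asymp|a_{j_*}|$. In case (II) with $f'<0$ we have $F(s_*)\asymp R$, so
$\|z\|\asymp|a_{j_*}|R/t_1$. Substituting in \eqref{split} gives the formula.
\qed

\section{The structure of a frequency resonance}\label{res}

\begin{Proposition}\label{resonant}
Let $p/q$ be convergents of $\alpha$ with $q\to\infty$, and let
$\delta=|q\alpha-p|$. Let $k=mq+r\ge cq$, where $c>0$ is fixed and
$-q/2<r\le q/2$. Suppose that $(m+1)\delta$ is tiny. Then
$|G_k|=\lambda^{k+o(k)}$ if $k<q/2$. If $k\ge q/2$, then
$|G_k|=\Gamma_ke^{o(k)}$, with $\Gamma_k$ given by \eqref{Gamma} for this $q$.
\end{Proposition}

Let $\varsigma=\sgn(q\alpha-p)$, and let $(\theta,\nu)$ be the type attached to $k$
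in Proposition~\ref{exist}. Since $k\delta<1$, there is $\rho_*\in[0,\frac12]$ with
$\rho_*\equiv\theta-kp/(2q)\bmod 1$. At frequency $p/q$, let $E_*$ be the right
endpoint of $\{\rho=\rho_*\}$ if $\varsigma=1$, and the left endpoint if
$\varsigma=-1$. Consider the dual operator on $\Z+\nu$ with potential
$2\cos2\pi(\theta+\phi+xp/q)$. Let $D(\phi)$ be $\lambda^q$ times the trace of its
transfer matrix over a period, at energy $E_*$. By (R1),
\begin{equation}\label{chambers}
D(\phi)=\pm\big(2\lambda^q+4\sin^2\pi q\phi\big).
\end{equation}
Reflection about $0$ or about $q/2$ changes $\phi$ to $-\phi$.

\subsection{Two sites in each period}

\begin{Lemma}\label{site}
Along a subsequence there is a site $0<x_1<q/2$ such that, at $\phi=0$ and
$E=E_*$, the determinants $P_{(-x_1,x_1)}$ and $P_{(x_1,q-x_1)}$ are both
$\approx1$.
\end{Lemma}

\begin{proof}
Define the data of a solution at $y\in\{0,q/2\}$ to be
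$(u(y),u(y+1)-u(y-1))$ if $y$ is a site, and
$(u(y+\frac12)+u(y-\frac12),u(y+\frac12)-u(y-\frac12))$ otherwise. Let
$u^+,u^-$ have data $(1,0),(0,1)$ at $0$, and let $\tilde u^+,\tilde u^-$ have
these data at $q/2$. Put $p^\pm(x)=\lambda^xu^\pm(x)$ and
$\tilde p^\pm(x)=\lambda^{q/2-x}\tilde u^\pm(x)$. At $\phi=0$, the two
determinants are constant multiples of $p^+p^-$ and $\tilde p^+\tilde p^-$ at
$x_1$.

Let $\left(\begin{smallmatrix}\sa&\sbb\\ \scc&\sd\end{smallmatrix}\right)$ be
$\lambda^{q/2}$ times the map from data at $0$ to data at $q/2$. Then
\[
\sa\sd-\sbb\scc=\lambda^q,\qquad
D(\phi)=\sa(\phi)\sd(-\phi)+\sa(-\phi)\sd(\phi)+\sbb(\phi)\scc(-\phi)+\sbb(-\phi)\scc(\phi).
\]
By Lemma~\ref{upper}, all these functions and their $\phi$-derivatives are at most
$e^{o(q)}$. So along a subsequence, each value at $\phi=0$ that we consider is
either tiny or \emph{large}, meaning $\approx1$. By \eqref{chambers}, $\sa\sd$ and
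$\sbb\scc$ are tiny. Differentiating both identities twice, we find
\begin{equation}\label{dd}
\pm2\pi^2q^2=\sbb''\scc+\sbb\scc''-2\sa'\sd'=\sa''\sd+\sa\sd''-2\sbb'\scc' .
\end{equation}

\textbf{Case 1: All four entries are tiny.}
By \eqref{dd}, $\sa',\sbb',\scc',\sd'$ are large. By variation of constants, $\sa'$
is a linear combination of the numbers $p^+(x)\tilde p^-(x)$, $0<x<q/2$, with
bounded coefficients. So $p^+$ and $\tilde p^-$ are both large at some $x_1$.
Comparing data gives, for all $\phi$,
\[
\sbb p^+-\sa p^-=-\lambda^{2x}\tilde p^-,\qquad
\sa\tilde p^++\scc\tilde p^-=\lambda^{q-2x}p^+ .
\]
At $x_1$, these show that $\lambda^{2x_1}$ and $\lambda^{q-2x_1}$ are tiny. Their
$\phi$-derivatives then show that $\sbb'p^+-\sa'p^-$ and
$\sa'\tilde p^++\scc'\tilde p^-$ are tiny. Hence $p^-$ and $\tilde p^+$ are large
at $x_1$ too.

\textbf{Case 2: Some entry is large.}
Say $\sa$ is large; the other entries are treated in the same way. Then $\sd$ is
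tiny. If $\sbb$ and $\scc$ were both tiny, then $(\sa\sd-\sbb\scc)'=0$ would make
$\sd'$ tiny, contradicting \eqref{dd}. So a row or a column consists of large
entries. It follows that at one of the points $0$, $q/2$, all four functions
$p^\pm,\tilde p^\pm$ have large data.

Suppose that at each of the $65$ sites of $(0,q/2)$ nearest to that point, one of
the four is tiny. Among any five consecutive sites, one function is then tiny at
two sites $x<x'$. Since its data are large, $x'-x\ge2$, and $P_{(x,x')}$ is tiny
by \eqref{poisson}. As a function of the phase at $x+1$, this determinant is one
of three trigonometric polynomials, of degrees $1,2,3$, with unimodular leading
coefficients. Together they have $12$ complex zeros. We have found $13$ sites whose
phases are each within $o(1)$ of one of these zeros. But these phases stay apart,
since $p/q$ tends to an irrational number. This is a contradiction.
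\end{proof}

\subsection{Reduction to the chain}
We now let the frequency vary, $\alpha'=(p+\varsigma\delta')/q$ with
$\delta'\ge0$. Call the sites $\pm x_1+q\Z$ \emph{marked}. For consecutive marked
sites $x<x'<x''$, \eqref{poisson} shows that every solution satisfies
\begin{equation}\label{schur}
\frac{P_{(x,x'')}}{P_{(x,x')}P_{(x',x'')}}\,u(x')
=\frac{\lambda^{x'-x}}{P_{(x,x')}}\,u(x)+\frac{\lambda^{x''-x'}}{P_{(x',x'')}}\,u(x'').
\end{equation}
This is the Schur complement $Z(E)$ of $E-K$ on the marked sites. We have
$\partial_EZ=1+X^*X$, where $X$ extends a solution to the unmarked sites. By
Lemmas~\ref{upper} and~\ref{site}, as long as the phase, $\delta'$ and $E-E_*$
vary by at most a suitable $e^{-o(q)}$, the denominators in \eqref{schur} remain
$\approx1$ and
\begin{equation}\label{dZ}
1\le\partial_EZ\le e^{o(q)} .
\end{equation}

There are two kinds of bonds between marked sites. Let $t_1$ be the coefficient
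that has the larger modulus at $\delta'=0$, $E=E_*$, and let $t_2$ be the other.
If $r'$ is the length of the bond $t_1$, then
\[
t_1\approx\lambda^{r'},\qquad t_2\approx\lambda^{q-r'},\qquad r'\le q/2+o(q).
\]
The cells are the bonds $t_1$. They are centred at the points $jq$, with
$j\in\Z+\kappa$, and the phase at $jq$ is shifted by $\phi=\varsigma j\delta'$. By
the reflection symmetry, the $t_i$ are even functions of the phase shift at the
centre of the bond, and the two diagonal coefficients of a cell are $F(\phi)$ and
$F(-\phi)$. So \eqref{schur} has the form \eqref{ssh}. Along a subsequence, either
$r'=o(q)$, which will be case (I), or $r'\ge c'q$, which will be case (II).

At $\delta'=0$ and $E=E_*$, computing the trace from \eqref{schur} gives
\[
F(\phi)F(-\phi)-t_1(\phi)^2-t_2(\phi)^2=D(\phi)/P(\phi),\qquad
t_1(\phi)t_2(\phi)=\lambda^q/P(\phi),
\]
where $P$ is the product of the two determinants of Lemma~\ref{site}. Changing the
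signs of the amplitudes lets us choose the signs of $t_1$ and $t_2$ freely. By
\eqref{chambers}, we can choose them so that $t_1>0$ and
\[
\sigma\big[F(\phi)F(-\phi)-(t_1(\phi)+t_2(\phi))^2\big]=-4\sin^2(\pi q\phi)/|P(\phi)| .
\]
Put $B=2\pi q|P(0)|^{-1/2}\approx1$ and $s=\varsigma B\phi$. Then the left side is
$-s^2+O(s^4e^{o(q)})$. In case (II), $F(0)$ is tiny, so comparing second
derivatives gives $\sigma=1$ and $\partial_sF=\pm1+o(1)$.

We may also change the overall sign of $Z$. In case (I) we make $F(0)>0$, and in
case (II) we make $F(0)$ increase with $\varsigma E$. In both cases
$\sigma F(0)$ increases with $\varsigma E$. Indeed, in case (I) the band next to
$E_*$ lies on the side $\varsigma$, and in that band
$\sigma(F(0)^2-\gamma^2)>0$.

Choose $\omega=e^{o(q)}$ larger than $q$ and than all the quantities $e^{o(q)}$
above, including the bounds on derivatives given by Lemma~\ref{upper}. Put
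$f=F(0)-F$. For $|E-E_*|\le\omega^{-50}$ and $B\delta'\le s_0$, we obtain a chain
$J_E$ with step $B\delta'$ that satisfies (H1)--(H3).

Let $K'$ be the restriction of $K$ to the largest interval whose marked sites are
those of the chain. Then $E$ is an eigenvalue of $K'$ exactly when
$e_i(E)=F(0;E)$ for some $i$, where $e_i(E)$ are the eigenvalues of $J_E$. By
\eqref{dZ}, $\sigma(F(0;E)-e_i(E))$ increases with $\varsigma E$, at a rate between
$1$ and $\omega$. So for each $i$ in the range of Proposition~\ref{model} there is
one solution $E_i$, the numbers $\varsigma E_i$ increase with $i$, and
\begin{equation}\label{freeze}
|E_{\iota+1}-E_\iota|\approx g_\iota\quad\text{for the chain }J_{E_\iota}.
\end{equation}

\subsection{Matching the labels}
Put $W=\lceil qs_0/(2B\delta')\rceil$. This scale is admissible for $\alpha'$ by
Lemma~\ref{adm}, and the interval of $K'$ lies between $[-W,W]$ and $[-3W,3W]$. By
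Proposition~\ref{model}(1), the eigenvector of $K'$ for $E_i$ is a mode with error
at most $\lambda^{W/4}$. Let $d_i$ be its label. We consider $1\le i\le m+7$ in
case (I), and $-3\le i\le m+7$ in case (II).

\textbf{Step 1: $d_i$ is independent of $\delta'$, and $d_i\equiv k\bmod2q$.}
The mode depends continuously on $\delta'$ while the number of cells is constant.
When two end cells are added, we switch on their bonds continuously. This does not
affect the numbering, since the new cells have $\sigma\Pi_e<0$. The resulting
vectors remain modes, since they are negligible at the ends. So $d_i$ is constant.

Now fix $q$ and let $\delta'\to0$ through irrational $\alpha'$. By
Proposition~\ref{model}(1), $E_i$ accumulates only at the endpoints of the set
$\{\rho=\rho_*\}$ of the frequency $p/q$. By Lemma~\ref{label} and the continuity
of $\rho$, we get $(d_i-k)p/(2q)\in\Z$. Also $d_i-k$ is even. Since $p$ and $q$
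are coprime, $2q$ divides $d_i-k$.

\textbf{Step 2: No label is skipped.}
Take $\delta'=\delta$. Then $\sqrt T$ is tiny, so Propositions~\ref{model}(1)
and~\ref{loc} give $d_i=o(W)$. The modes are thus negligible outside
$[-\e W,\e W]$, for every fixed $\e>0$. By Lemma~\ref{sep}, the $E_i$ are
separated by at least $\lambda^{o(W)}$. By Lemma~\ref{label}, $E_i$ is within
$\lambda^{W/5}$ of an endpoint of $I_{d_i}$.

On $I_d$, for $d\in k+2q\Z$ in this range, we have
$\rho=\rho_*-\varsigma d\delta/(2q)$. So $d_i$ is non-decreasing, and takes each
value at most twice. Let $d\in k+2q\Z$ lie strictly between the first and last
labels. Then $d\neq0$, because $I_0$ is unbounded. Each of the two modes of label
$d$ in Proposition~\ref{exist} has energy within $\lambda^{W/2}$ of some $E_i$,
and $d_i=d$ by Lemma~\ref{sep}. So $d$ occurs exactly twice.

\textbf{Step 3: The first labels.}
Take $B\delta'=s_0/(10C_1)$, so that $W\asymp q$ and $\delta'\approx1$. Let
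$1\le\iota\le4$ with $\iota\equiv2\kappa\bmod2$. By
Proposition~\ref{model}(3) and \eqref{poisson}, the modes for $E_\iota$ and
$E_{\iota+1}$ attain their maxima at $2|x|=\iota q+r''+o(q)$. Here $r''=r'$ in
case (II) with $f'<0$, and $r''=-r'$ otherwise. By Proposition~\ref{loc},
\[
|d_\iota|=\iota q+r''+o(q),\qquad |d_{\iota+1}|=\iota q+r''+o(q).
\]
Apply this to two consecutive such values $\iota$, $\iota+2$. By Step 2, $d_i$
increases in steps of $0$ or $2q$. This forces $d_{\iota+2}=d_{\iota+1}+2q$ and
$d_{\iota+1}>0$, and then $d_\iota=d_{\iota+1}$. So the labels come in pairs
$d_\iota=d_{\iota+1}$ with $\iota\equiv2\kappa\bmod 2$, and increase by $2q$ from
one pair to the next. Since $k\ge cq$, we conclude that
\begin{equation}\label{match}
k=d_\iota=d_{\iota+1}=\iota q+r''+o(q)
\end{equation}
for some $\iota\equiv2\kappa\bmod 2$ with $\iota\ge0$, and $\iota\ge1$ in case
(I). In particular $r'=|r|+o(q)$.

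\subsection{Proof of Proposition \ref{resonant}}
By Step 2, \eqref{match} and \eqref{freeze}, $|G_k|\approx g_\iota$. The parameters
$\delta$, $\Lambda$, $t_1$ of the chain are $\approx\delta$, $\lambda^{q/2}$,
$\lambda^{|r|}$ respectively. Changes by such factors affect the formulas only by
$e^{o(k)}$.

We next identify $\gamma$. In case (I), $\gamma\approx1$. In case (II), let
$\gamma_*$ be its value at $\delta'=0$, $E=E_*$. The edges of the gap of $p/q$ at
$E_*$ solve $F(0;E)=\pm(t_1+t_2)$. So by \eqref{dZ}, the length of that gap is
$\approx\gamma_*$, and both vanish together. Again by \eqref{dZ}, and by
Proposition~\ref{model}(1),
\[
|\gamma-\gamma_*|\le\omega^Ct_1(\delta+|E_\iota-E_*|)\le\omega^{C'}t_1(\gamma+\gamma_*+\sqrt T).
\]
If $r=q/2$, then $\gamma_*=0$ by (R2), so $\gamma^2\le T$. If $r\ne q/2$, then
$\gamma_*\approx t_1$. This is clear when $t_1\ge2|t_2|$, and follows from (R2)
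and (R3) otherwise. Hence $\gamma\approx\lambda^{|r|}$ and $t_1>|t_2|$.

If $r\ne q/2$, then $\iota=0$ exactly when $k<q/2$. In case (I) neither occurs.
In case (II), let $\delta'\to0$. By Step 1 of the proof of
Proposition~\ref{model}(2), $E_0$ and $E_1$ tend to opposite edges of the open gap
of $p/q$, while all $E_i$ with $i\ge1$ tend to the same edge. So
$G_k(\lambda,\alpha')$ contains the midpoint of that gap exactly when $\iota=0$.
By (R2), this means $k=r$.

Along a subsequence, one of the following two cases holds.

\textbf{Case 1: $(m+1)\delta\le\lambda^{q/2}e^{o(q)}$.}
Then $\Theta=e^{o(k)}$ and $\hat\delta\approx\lambda^{q/2}$. Up to factors
$e^{o(k)}$, Proposition~\ref{model}(2) gives
\[
|G_k|=\lambda^k\ \ (k<q/2),\qquad
\delta\lambda^{q/2-|r|}\ \ (k>q/2,\ r\ne q/2),\qquad
(\delta\lambda^{q/2})^{1/2}\ \ (r=q/2).
\]
This is the claim.

\textbf{Case 2: $\lambda^{q/2}/((m+1)\delta)$ is tiny.}
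Use Proposition~\ref{model}(3). If $m\to\infty$, then $\iota=m+O(1)$, and both
$g_\iota$ and $\Gamma_k$ equal $\Theta e^{o(k)}$. Let $m$ be bounded. If
$\iota=0$, then $g_0\approx\lambda^{r'}\approx\lambda^k$. If $\iota\ge1$, then by
\eqref{match}
\[
g_\iota\approx\lambda^k\delta^{2-2\iota}\quad(r''=-r'),\qquad
g_\iota\approx\lambda^k\delta^{2-2\iota}\max\{\delta,\lambda^{r'}\}^{-2}\quad(r''=r').
\]
If $r'/q$ stays away from $\frac12$, then $\iota=m$ and $r''=r+o(q)$, and these are
the first two lines of \eqref{Gamma}. (The two lines agree when $r=o(q)$.) If
$r'/q\to\frac12$, write $k=(i+\frac12)q+o(q)$. Then $g_\iota$ and the claimed
value are both $\approx\lambda^k\delta^{-2i}$, whichever of the two possible
values $\iota$ and $m$ take. \qed

\section{Sharp spectral applications for AMO}

We return to the notation of the introduction. Note that $m\delta\le1$.

\subsection{Proof of Theorem \ref{main}}
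It suffices to prove the formula along a subsequence of any given sequence
$k\to\infty$. If $(m+1)\delta$ is tiny along a subsequence,
Proposition~\ref{resonant} applies.

Otherwise $(m+1)\delta\ge e^{-o(q)}$. Then $\delta=e^{o(k)}$ and
$\Theta=\lambda^{mq}e^{o(k)}$, so $\Gamma_k=\lambda^{k+o(k)}$. Put $W=100k$, and
let $q^*$ be the largest denominator of a convergent with $q^*\le200W$. Then
$\delta^*=\|q^*\alpha\|_{\R/\Z}<1/(200W)$.

If $q^*=q$, or if $\delta^*\ge e^{-o(q^*)}$, then $W$ is admissible by
Lemma~\ref{adm}, and Proposition~\ref{nonres} applies. In the remaining case we
may assume that $2k<q^*\le200W$ and $\delta^*\le e^{-cq^*}$.
Proposition~\ref{resonant}, applied with $q^*$, again gives
$|G_k|=\lambda^{k+o(k)}$. \qed

\subsection{Proof of Theorem \ref{rates}}
Write $\delta=e^{-\beta_nq}$, so that $\limsup\beta_n=\beta(\alpha)$.

For $m\ge1$, the number $\min\{1,\Lambda/(m\delta)\}$ is at least $\Lambda$ and at
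least $\Lambda/(m\hat\delta)$. So $\Theta\ge\lambda^{mq}$ and
$\Theta\ge\lambda^{mq}(m\hat\delta)^{-2}$. Since $2k\ge q$, in all cases
\[
(m+1)^2\,\Gamma_k\ge\lambda^k\,\delta/\hat\delta\ge\lambda^k(\delta/\hat\delta)^{2k/q}
=e^{-k\max\{h,2\beta_n\}} .
\]
If $\delta\ge\Lambda$, then $\Theta\le(\Lambda/\delta)^{2m}$ gives
$\Gamma_k\le\lambda^k\delta^{-2k/q}=e^{-k(h-2\beta_n)}$. If $\delta<\Lambda$, then
$2\beta_n>h$, and we use only $|G_k|\le8$. By Theorem~\ref{main}, all limit points
of $\ln|G_k|/k$ lie between the two asserted values. This completes the proof when
$\beta(\alpha)=0$.

Let $\beta(\alpha)>0$, and choose a subsequence with $\beta_n\to\beta(\alpha)$.
For $k=\lfloor q/2\rfloor+1$ we have $m=1$ and $r=-q/2+O(1)$. So $\Gamma_k$ equals
$\min\{\delta,\Lambda\}$ up to a factor depending only on $\lambda$, and
\[
\frac{\ln|G_k|}k\longrightarrow-\max\{h,2\beta(\alpha)\}.
\]
For $k=mq$ with $m=\max\{q,\lfloor\Lambda/\delta\rfloor\}$, we have $2k<q_{n+1}$
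for large $n$. Also $\ln(\delta\hat\delta)=o(k)$ and
$\ln\Theta=-k\max\{h-2\beta_n,0\}+o(k)$. So
\[
\frac{\ln|G_k|}k\longrightarrow-\max\{h-2\beta(\alpha),0\}.
\]
\qed

\end{document}
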